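\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\tame}{\mathbf 1_{\rm tame}}
\newcommand{\A}{\mathsf A}
\newcommand{\D}{\mathsf D}
\newcommand{\h}{\mathbf h}
\newcommand{\m}{\mathfrak m}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\ep}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\medskip\noindent\textbf{#1} \textsf{#2}}

\begin{document}
\title[The Hilbert transform along variable polynomial curves]{The Hilbert transform along variable polynomial curves: the full $L^p$ range without curvature}
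\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma(x,t)$ be a polynomial in $t$ whose coefficients are arbitrary measurable functions of $x$. We prove that the Hilbert transform along the associated variable curve is bounded on $L^p(\R^2)$ for every $1<p<\infty$, with a constant depending only on $p$ and the degree. No curvature or non-degeneracy is assumed. This answers the singular integral part of a question of V.~Lie. For lines, it extends the theorem of Bateman and Thiele from $p>3/2$ to the full range.

The main new ingredient is a bound $O(\delta^{-\ep})$, on every $L^p$ with $p>1$, for the maximal operator over $\delta$-popular tubes of all lengths and widths.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the first of the three themes studied by Lie in \cite{L}, in the case left open there: the curves are allowed to be flat.

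\medskip
\noindent\textbf{Main Problem.} \textit{Let $a_1,\dots,a_d:\R\to\R$ be measurable, and let $\Gamma$ be the family of curves $(t,-\gamma(x,t))$, where}
\begin{equation}\label{gamma}
\gamma(x,t):=\sum_{j=1}^d a_j(x)\,t^j .
\end{equation}
\textit{Decide for which $p$ the following operators are bounded on $L^p(\R^2)$:}
\begin{itemize}
\item \textbf{the Hilbert transform along $\Gamma$},
$$H_\Gamma f(x,y):=\mathrm{p.v.}\int_\R f(x-t,y+\gamma(x,t))\,\frac{dt}t\,;$$
\item \textbf{the maximal operator along $\Gamma$},
$$M_\Gamma f(x,y):=\sup_{h>0}\frac1{2h}\int_{-h}^h|f(x-t,y+\gamma(x,t))|\,dt .$$
\end{itemize}

If $a_1\equiv0$, both are bounded for $1<p<\infty$. This is the model case of the Main Theorem of \cite{L}. The second of the closing questions of that paper asks whether the curvature and non-degeneracy hypotheses can be removed, so that the linear term is admitted.

\subsection{Main results}

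Put $Q_x(s):=\gamma(x,x-s)$. For an interval $I\ni x$ and $w>0$, consider the tube
$$\{(s,y'):\ s\in I,\ |y'-y-Q_x(s)|\le w\}$$
around the curve through $(x,y)$. Call it \emph{$\delta$-popular} if
$$\big|\{x'\in I:\ |I|\sup\nolimits_I|Q'_{x'}-Q'_x|\le w\}\big|\ge\delta|I| .$$
Let $M_{\Gamma,\delta}f(x,y)$ be the supremum of the averages of $|f|$ over these $\delta$-popular tubes.

\medskip
\noindent\textbf{Main Theorem.} \textit{Let $\gamma$ be as in \eqref{gamma} and let $1<p<\infty$. Then}
\begin{enumerate}
\item[(I)] $\|H_\Gamma f\|_{L^p(\R^2)}\le C(d,p)\,\|f\|_{L^p(\R^2)}$;
\item[(II)] $\|M_{\Gamma,\delta}f\|_{L^p(\R^2)}\le C(d,p,\ep)\,\delta^{-\ep}\|f\|_{L^p(\R^2)}$ \textit{for all $0<\delta\le1$ and $\ep>0$.}
\end{enumerate}

\medskip
The range in (I) is optimal, as $\gamma\equiv0$ shows. The statement is new already for $d=1$.

\begin{corollary}\label{lines}
For every measurable $u:\R\to\R$, the Hilbert transform along the vector field $(1,u(x))$ is bounded on $L^p(\R^2)$ for all $1<p<\infty$.
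\end{corollary}

\begin{corollary}\label{radii}
If $h$ is restricted to any $n$ values in the definition of $M_\Gamma$, the resulting operator has $L^p$ norm at most $C(d,p)\log(2+n)$, for all $1<p<\infty$.
\end{corollary}

\begin{observation}
We do not prove that $M_\Gamma$ itself is bounded when $a_1\not\equiv0$. For $d=1$ that is the one-variable case of Zygmund's conjecture; Part (II) and Corollary \ref{radii} are what we obtain toward it. We also do not treat the non-polynomial curves covered by \cite{L}.
\end{observation}

\subsection{Main ideas and relevance of the results}

Once the linear term is present, there is no decay in the height of the phase. We use a density parameter $2^{-m}$ instead, and interpolate an $L^2$ bound $2^{-cm}$ with $L^p$ bounds $2^{\ep m}$. The difficulty is to sum over the vertical frequencies with so small a loss.
\begin{itemize}
\item For $p>2$ we decompose the set on which the operator is tested by a greedy selection of tubes.
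\item For $p<2$ we use Part (II). Its proof works with densities in $[\delta,\frac32\delta)$, a range too narrow for two popular groups of curves to merge. In a $TT^*$ argument the sum over frequencies then telescopes to a positive kernel, which is controlled by optional stopping.
\end{itemize}

Several ingredients are borrowed. The decomposition by density goes back to C.~Fefferman \cite{F}. Restarting it when a counting function grows is due to Lie \cite{LPC}, and the metric language follows Zorin-Kranich \cite{ZK}. Paying for many trees with high moments is in the spirit of Carleson \cite{Ca}. Popular rectangles were introduced by Lacey and Li \cite{LL2}. Deducing vector-valued bounds from $L^2$ estimates off an exceptional set is the strategy of Bateman and Thiele \cite{BT}. No Carleson-type theorem is used as an input.

\subsection{Historical background; motivation}

\step{}{The non-zero curvature case.} Monomial curves were treated in \cite{GHLR}, and general sums of nonlinear powers in \cite{L}. For $p=2$ the polynomial case corresponds to the theorem of Stein and Wainger \cite{SW}.

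\step{}{The zero-curvature case.} After the single annulus estimates of Lacey--Li \cite{LL1} and Bateman \cite{B3}, Bateman and Thiele \cite{BT} proved Corollary \ref{lines} for $p>3/2$. For Lipschitz fields of two variables, an $L^2$ bound appears in the recent preprint \cite{O}. See \cite{DP} for a survey.

The closest predecessors of Part (II) concern $d=1$. They are the weak $L^2$ bound $\delta^{-1/2}$ of \cite{LL2}, for a larger operator, and Bateman's estimates \cite{B1,B2} for parallelograms of one fixed width.

\step{}{The hybrid case.} For general \eqref{gamma} and $p=2$, Part (I) is equivalent to the $L^2$ bound for the polynomial Carleson operator \cite{LPC}. Gaitan and Lie \cite{GL} obtained the $L^2$ bound for sums of real powers with a linear term but no quadratic one. We know of no earlier bound for general \eqref{gamma} with $d\ge2$ and $p\ne2$.

\subsection{Structure of the paper}

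Section \ref{Not} fixes notation. Section \ref{Prep} reduces Part (I) to Theorems \ref{L2} and \ref{Lp}, which are proved in Sections \ref{SL2} and \ref{SLp}. Part (II) is proved in Section \ref{SM}. Section \ref{SC} contains the corollaries, and Section \ref{SF} some open questions.

\section{Notation}\label{Not}

Implicit constants may depend on $d$ and on all exponents. The number $\ep>0$ is arbitrarily small and may change from line to line. $M$ is the dyadic maximal operator in the first variable, and $M_y$ is the uncentered one in the second.

We write $I_k(x)$ for the dyadic interval of length $2^{-k}$ containing $x$, and call $k$ a \emph{time}. The Haar function $\h_I$ equals $\pm1$ on the halves of $I$. We write $\av u_I$ for the average of $u$ on $I$, and put $\av u_{s,I}:=\av{|u|^s}_I^{1/s}$. The \emph{density} of $E$ in $I$ is $\av{\one_E}_I$.

\step{}{Curves.} The letter $Q$ denotes a real polynomial of degree at most $d$. Put
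$$\|Q\|_I:=|I|\sup_I|Q'|,\qquad \mu_I(Q,r):=\frac{|\{t\in I:\|Q_t-Q\|_I\le r\}|}{|I|}.$$
There is $D=D(d)\ge2$ such that, for each half $I'$ of $I$,
\begin{equation}\label{metric}
2\|Q\|_{I'}\le\|Q\|_I\le D\|Q\|_{I'} .
\end{equation}
With $f^Q(t,v):=f(t,v+Q(t))$, define
$$\A_I^Qf(x,y):=\av{f^Q(\cdot,y-Q(x))}_I,\qquad \D_I^Qf(x,y):=\av{f^Q(\cdot,y-Q(x))\,\h_I}_I .$$

\step{}{Vertical kernels.} Convolutions act in the second variable, and $g^*(y):=g(-y)$. A \emph{width} is a number $w\in2^{\mathbb Z}$. Set
$$\chi_w:=\tfrac1{2w}\one_{[-w,w]},\qquad h_w:=\tfrac12\big(\chi_w(\cdot-w)-\chi_w(\cdot+w)\big),\qquad\phi_w:=\chi_w^{*6},$$
the last being a sixfold convolution. Then
$$\widehat\phi_w-\widehat\phi_{2w}=|\widehat h_w|^2\,\widehat\chi_w^{\,4}\,(1+\cos^2w\eta+\cos^4w\eta).$$
By the Fej\'er--Riesz theorem,
\begin{equation}\label{LP}
\Delta_w:=\phi_w-\phi_{2w}=\psi_w^**\psi_w,\qquad\psi_w=h_w*\kappa_w,
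\end{equation}
where $\kappa_w=w^{-1}\kappa(\cdot/w)$ and $\kappa$ is real, Lipschitz and compactly supported.

\step{}{Stopping families.} A family $\J$ of dyadic intervals is \emph{$\Lambda$-Carleson} if $\sum_{J\in\J,\,J\subset I}|J|\le\Lambda|I|$ for every $I$. It is \emph{sparse} if this holds with $\Lambda=2$. The \emph{corona} $\C(J)$ consists of the intervals $I$ for which $J$ is the smallest member of $\J$ containing $I$. For $t\in J$, let $\omega_J(t):=\#\{J'\in\J:t\in J'\subset J\}$. For each $i$, the sets $\{\omega_J=i\}$, $J\in\J$, are disjoint. This and the John--Nirenberg inequality give
\begin{equation}\label{omega}
\sum_J\one_J\,\omega_J^{-2}\le2,\qquad\av{\omega_J}_{q,I}\lesssim_q\Lambda\quad(I\in\C(J),\ q<\infty).
\end{equation}
We use the Carleson embedding theorem in the following form: if $c_I\ge0$ and $\sum_{I\subset J}c_I\lesssim|J|$ for all $J$, then $\sum_Ic_I\av u_{s,I}^2\lesssim\|u\|_2^2$ for $1\le s<2$.

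\section{Preparatives for the Main Theorem}\label{Prep}

\subsection{The dyadic operators}

Fix $N$, and a measurable map $x\mapsto Q_x$ on $[0,1)$ with finitely many values. Only times $0\le k\le N$ are considered. Fix $\iota\in\{0,1\}$ and numbers $|c_I|\le1$, and let $e_k(x):=c_I\h_I(x)$ with $I=I_{k+\iota}(x)$. Define
$$Tf:=\sum_{k<N}e_k(x)\,\D^{Q_x}_{I_k(x)}f,\qquad
\M_\delta f:=\sup\big\{\phi_w*\A_{I_k(x)}^{Q_x}|f|:\ \mu_{I_k(x)}(Q_x,w)\ge\delta\big\}.$$

\begin{theorem}\label{dyadic}
For $1<p<\infty$, uniformly in all the data,
$$\mathrm{(i)}\quad\|Tf\|_p\lesssim\|f\|_p,\qquad\qquad\mathrm{(ii)}\quad\|\M_\delta f\|_p\lesssim\delta^{-\ep}\|f\|_p .$$
\end{theorem}

This implies the Main Theorem. Indeed, by Petermichl's theorem \cite{P,Hy}, the Hilbert transform of $u\in C_c^\infty(\R)$ is a constant multiple of an average, over dilated and translated dyadic grids, of the absolutely convergent series
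$$\sum_I\av{u\h_I}_I(\h_{I_-}-\h_{I_+}).$$
Apply this at $x$ to $u(s)=f(s,y+Q_x(s))$, with $f\in C_c^\infty(\R^2)$. By Fatou's lemma we may keep finitely many generations and assume that the $a_j$ are simple. The intervals of the top generation do not interact, and after rescaling we obtain $T$.

For Part (II), enclose each interval in one of comparable length from one of three dyadic grids. This changes $w$ and $\delta$ by bounded factors. By monotone convergence we may keep finitely many generations and require $w\ge w_0$. Finally, approximate $Q_x$ to within $w_0$ by a simple function, off a set of arbitrarily small measure.

\subsection{Three lemmas}

A \emph{forest of size $L$} is a finite family of triples $a=(I_a,Q_a,E_a)$, where the sets $E_a\subset I_a$ are pairwise disjoint and $\sum_a\one_{I_a}\le L$.

\begin{lemma}[Selection]\label{select}
Let $\J_0\ni[0,1)$ be $\Lambda$-Carleson, let $n\ge1$ and let $r>0$. There is a $\frac{\Lambda+1}{1-2^{-n}}$-Carleson family $\J\supset\J_0$, and for each $J\in\J$ there are pairs $(I_a,Q_a)$ with $I_a\in\C(J)$ and $\sum_a\one_{I_a}\le4^{n+1}$, with the following property. If $I\in\C(J)$ and $\mu_I(Q,r)\ge2^{-n}$, then some pair of $J$ satisfies $I_a\supset I$ and $\|Q-Q_a\|_I\le2r$.
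\end{lemma}

\begin{proof}
Start with $J=[0,1)$ and go through the intervals $I\subset J$ by decreasing length. Select a pair $(I,Q)$ whenever it violates the conclusion. Stop at the maximal $I\subsetneq J$ that belong to $\J_0$ or lie strictly inside the intervals of more than $4^n$ selected pairs. Put these in $\J$, and start afresh in each of them.

For a given $J$, the sets $\{t\in I_a:\|Q_t-Q_a\|_{I_a}\le r\}$ are disjoint. Hence at most $2^n$ pairs share an interval, and $\sum_a|I_a|\le2^n|J|$. The stopping intervals of the second kind therefore have total length at most $2^{-n}|J|$. Summing a geometric series gives the Carleson constant.
\end{proof}

For a finite family $\I$ of intervals, let $S_\I u(x)$ be the sum of
$$\sup_{k_1,k_2}\Big|\sum_{\substack{k_1\le k<k_2\\ I=I_k(x)\in\I}}e_k(x)\av{u\h_I}_I\Big|,\qquad
\Big(\sum_{x\in I\in\I}|\av{u\h_I}_I|^2\Big)^{1/2}\qquad\text{and}\qquad\sup_{x\in I\in\I}\av{|u|}_I .$$

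\begin{lemma}[Forest estimate]\label{forest}
Take a forest of size $L$, put $E:=\bigcup_aE_a$, and let $1\le s<2$. Let $\I_a(v)$ be families of subintervals of $I_a$ on which $\av{|g^{Q_a}(\cdot,v)|}_I\le\av{F^{Q_a}(\cdot,v)}_{s,I}$. Then
$$\sum_a\int_\R\int_{E_a}\big|S_{\I_a(v)}\,g^{Q_a}(\cdot,v)\big|^2\,dx\,dv\lesssim L^\ep\iint|F|^2\,(M\one_E)^{1-\ep}.$$
\end{lemma}

\begin{proof}
The operator $S_\I$ is of weak type $(1,1)$. Lacey's recursion \cite{La}, restarted each time from the maximal remaining intervals of $\I$, gives a sparse family $\mathcal S\subset\I$ with $S_\I u\lesssim\sum_{I\in\mathcal S}\av{|u|}_I\one_I$.

Put $\theta:=1-\ep$ and $1/r:=1-\theta/2$, so that $r<2$. Test against $u'\in L^2$ and use $\av{|u'|\one_{E_a}}_I\le\av{\one_{E_a}}_I^{\theta/2}\av{u'}_{r,I}$. This bounds the left side by a multiple of
$$\sum_a\sum_{I\subset I_a}c_a(I)\av{\one_{E_a}}_I^\theta,\qquad c_a(I):=|I|\int\one_{\{I\in\mathcal S_a(v)\}}\av{F^{Q_a}(\cdot,v)}_{s,I}^2\,dv .$$

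Let $G(t):=\|F(t,\cdot)\|_2$, and let $\J$ be the sparse family obtained by stopping whenever $\av G_{s,I}$ more than doubles. Fix $J\in\J$. Average $|F^{Q_a}|^s$ in $t$ over the next stopping intervals. This changes no average over an interval of $\C(J)$. By Minkowski's inequality, the $s$-th root of the result has $L^2_v$ norm $O(\av G_{s,J})$ for almost every $t\in J$. The Carleson embedding theorem now gives
$$\sum_{I\in\C(J),\,I\subset I'}c_a(I)\lesssim\av G_{s,J}^2|I'|\qquad\text{for all }I'.$$
By the inequalities of Kolmogorov and H\"older, the contribution of $\C(J)$ is at most a multiple of
$$\av G_{s,J}^2\sum_a\int_{I_a\cap J}(M\one_{E_a\cap J})^\theta\lesssim\av G_{s,J}^2\sum_a|E_a\cap J|^\theta|I_a\cap J|^\ep\le L^\ep\av G_{s,J}^2\av{\one_E}_J^\theta|J| .$$
Sum over $J$, using that $(M\one_E)^\theta$ is an $A_1$ weight.
\end{proof}

\begin{lemma}[Thin increments]\label{thin}
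Let $d_k=e_ku_k$, where $u_k$ takes values in a Hilbert space and is constant on intervals of length $2^{-k}$. Let $k_1(x)\le k_2(x)$ for $x\in E$. Suppose that, for every $x\in E$ and $l\in\{k_1(x),k_2(x)\}$, the set $\{x'\in E:k_1(x')\le l\le k_2(x')\}$ has density at most $\varrho$ in $I_l(x)$. Then
$$\int_E\Big\|\sum_{k=k_1(x)}^{k_2(x)}d_k(x)\Big\|^2dx\lesssim\varrho^{1/3}\sum_k\|d_k\|_2^2 .$$
\end{lemma}

\begin{proof}
Let $V$ be the operator that sums the corresponding martingale differences of a function. Put
\begin{equation}\label{dl}
\mathbf d(l):=2^l\,\one_{\{I_l(x)=I_l(x')\}} .
\end{equation}
The kernel of $VV^*$ vanishes unless the ranges $[k_1,k_2]$ and $[k_1',k_2']$ of $x$ and $x'$ meet. In that case it is $O(\mathbf d(\min(k_2,k_2'))+\mathbf d(\max(k_1,k_1')))$. H\"older's inequality gives $\|V^*g\|_2^2\lesssim\varrho^{1/3}\int|g|\,(M|g|^{3/2})^{2/3}$.
\end{proof}

\subsection{The decomposition by levels}

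Fix a width $w$ and let $\J_0:=\{[0,1)\}$. Obtain $\J_m$ from $\J_{m-1}$ by Lemma \ref{select}, with $n=m$ and $r=2^{m-2}w$. The family $\J_m$ is $O(m)$-Carleson.

Say that $x$ is \emph{$m$-attached} at time $k$ if some pair of the $\J_m$-corona containing $I_k(x)$ satisfies $I_a\supset I_k(x)$ and $\|Q_x-Q_a\|_{I_k(x)}\le2^mw$. The \emph{level} of $(x,k)$ is the least such $m\ge1$; it is finite for almost every $x$. Let $T_{w,m,J}$ be the part of $T$ with level $m$ and $I_k(x)\in\C(J)$, where $J\in\J_m$.

Each corona of $\J_m$ lies in a single corona of each earlier family, and attachment persists within a corona. So the times occurring in $T_{w,m,J}$ at $x$ form an interval $[\tau,\tau')$. Assign $x$ to a pair $a$ that attaches it at time $\tau$. This defines a forest of size $4^{m+1}$ with
\begin{equation}\label{attach}
\|Q_x-Q_a\|_{I_k(x)}\le2^{m+\tau-k}w\qquad(x\in E_a,\ k\ge\tau).
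\end{equation}
By \eqref{LP}, $T=\sum_{m\ge1}T_m$, where
$$T_mf:=\sum_w\sum_{J\in\J_m}\Delta_w*T_{w,m,J}f .$$
We may assume that the sum over $w$ is finite. Theorem \ref{dyadic}(i) follows by interpolation from the next two results.

\begin{theorem}[The $L^2$-case]\label{L2}
There is $c=c(d)>0$ such that $\|T_mf\|_2\lesssim2^{-cm}\|f\|_2$.
\end{theorem}

\begin{theorem}[The $L^p$-case]\label{Lp}
For $1<p<\infty$ and $\ep>0$, we have $\|T_mf\|_p\lesssim2^{\ep m}\|f\|_p$.
\end{theorem}

\section{The $L^2$-decay bound}\label{SL2}

After a Fourier transform in $y$, the operator $T_{w,m,J}$ acts at frequency $\eta$ by
$$T_J^\eta g(x)=e^{-i\eta Q_x(x)}\sum_{\tau\le k<\tau'}e_k(x)\av{ge^{i\eta Q_x}\h_{I_k(x)}}_{I_k(x)} .$$

\begin{proposition}\label{decay}
Put $\ell:=\lceil3m+\log_2(2+|w\eta|)\rceil$. For every $q\ge0$, the norm of $\omega_J^qT_J^\eta\omega_J^q$ on $L^2(J)$ is $O(\ell\,2^{\ep m})$. If $|w\eta|\ge2^{-m/2}$, it is $O(\ell\,2^{-cm})$.
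\end{proposition}

By \eqref{omega} and the Cauchy--Schwarz inequality, the case $q=1$ gives the same bounds for $\sum_JT_J^\eta$. Since $|\widehat\Delta_w(\eta)|\lesssim\min(|w\eta|^2,|w\eta|^{-2})$, summing over $w$ proves Theorem \ref{L2}.

\begin{proof}[Proof of Proposition \ref{decay}]
\step{Step 1.}{Localization.} Subdivide $\C(J)$ by stopping whenever $\av g_{3/2,I}$ more than doubles. Let $P$ run over the resulting sparse family, and let $T_P$ be the corresponding part of $T_J^\eta$. It suffices to show that
\begin{equation}\label{local}
\av{T_Pg}_{4,P}\lesssim B\av g_{3/2,P},
\end{equation}
where $B$ is the asserted bound. Indeed, duality gives $\|\sum_Pg_P\|_2^2\lesssim\sum_P\av{g_P}_{3,P}^2|P|$ for functions $g_P$ supported in $P$. By \eqref{omega} and \eqref{local},
$$\av{\omega_J^qT_Pg}_{3,P}\lesssim m^{2q}B\av{\omega_J^{-q}g}_{7/4,P},$$
and the Carleson embedding theorem concludes the argument.

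Normalize $\av g_{3/2,P}=1$. Let $\Theta(x)\le4$ be the maximum of $|\av{ge^{i\eta Q_x}}_I|+|\av{ge^{i\eta Q_x}\h_I}_I|$ over the intervals occurring in $T_Pg(x)$. The times $k<\tau+\ell$ contribute at most $\ell\,\Theta(x)$. For the remaining times, \eqref{attach} allows us to replace $Q_x$ by $Q_a$, with total error $O(2^{-2m})$.

What is left is a truncated transform of the martingale $Z^a_I:=\av{ge^{i\eta Q_a}}_I$. This martingale is bounded when stopped at the end of the corona of $P$. So for each $q'<\infty$, the maximum over $a$ of these maximal transforms has normalized $L^{q'}(P)$ norm $O(4^{m/q'})$. This proves the first bound.

\step{Step 2.}{The $TT^*$ argument.} Let $m\ge2$ and $|w\eta|\ge2^{-m/2}$. We claim that
\begin{equation}\label{Theta}
\av\Theta_{3/2,P}\lesssim2^{-c_1m}\qquad\text{for some }0<c_1=c_1(d)<1 .
\end{equation}
Linearize either term of $\Theta$ by a choice of intervals $I(x)$. Put $r:=2^{m-3}w$ and
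$$U_x:=\{x':\ I(x')\subset I(x),\ \|Q_x-Q_{x'}\|_{I(x')}\le r\}.$$
Let $\mathcal U$ consist of the intervals lying between $I(x)$ and some $I(x')$ with $x'\in U_x$. No such $x'$ is $(m-1)$-attached on $I(x')$. Hence, by Lemma \ref{select}, $\mu_I(Q_x,r)<2^{1-m}$ for every $I\in\mathcal U$.

The intervals $I^*\notin\mathcal U$ whose parent $I$ is in $\mathcal U$ are disjoint and cover $U_x$. Every $x'\in U_x\cap I^*$ satisfies $\|Q_x-Q_{x'}\|_I\le r$. Thus $|U_x|\le2^{2-m}|I(x)|$.

We use van der Corput's estimate $|\av{e^{iQ}}_I|\lesssim\|Q\|_I^{-1/d}$ (see \cite{SW}) on the halves of $I(x')$. For $I(x')\subset I(x)$, it bounds the $TT^*$ kernel by a multiple of
$$|I(x)|^{-1}\big(\one_{U_x}(x')+2^{-m/(2d)}\big).$$
As in Lemma \ref{thin}, this gives exponential decay on $L^2$. Interpolation with the maximal theorem on $L^{5/4}$ yields \eqref{Theta}.

\step{Step 3.}{Excursions.} Put $\lambda:=2^{-c_1m/2}$; we may assume that $m$ is large. By \eqref{Theta}, Step 1 and H\"older's inequality, the set $\{\Theta>\lambda\}$ contributes $O(\ell\,2^{-cm})$ to \eqref{local}. Off that set, $Z^a$ and its increments are at most $2\lambda$ in modulus at the relevant times $k\ge\tau+\ell$.

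Cut each $Z^a$ into excursions, starting a new one whenever it has moved by more than $4\lambda$. By orthogonality, the starting intervals have total length $O(\lambda^{-2}|I_a\cap P|)$. The relevant times of a point $x$ meet at most two excursions.

In each excursion, delete the increments larger than $8\lambda$. Such an increment ends the excursion on both halves, so the remaining martingale, started from $0$, is bounded by $12\lambda$. The maximum of the corresponding maximal transforms, over all $a$ and all excursions, has normalized $L^{q'}(P)$ norm $O(\lambda(4^m\lambda^{-2})^{1/q'})$. Taking $q'$ large proves \eqref{local}.
\end{proof}

\section{Proof of the Main Theorem, Part (II)}\label{SM}

We prove Theorem \ref{dyadic}(ii). Fix $1<p<2$, a function $0\le f\in L^p$, and $\sigma>0$. Put
$$s:=2/p,\qquad\mathbf E:=\sigma^{2-p}\|f\|_p^p .$$
The aim is a weak $L^2$ estimate in terms of $\mathbf E$, valid where a slightly larger maximal function is at most $\sigma$.

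\subsection{The energy}

For a large absolute constant $C_0$, put
$$f_w:=\psi_w*f,\qquad u_w:=\chi_{C_0w}*|h_w*f|,\qquad B_w:=\chi_{C_0w}*\chi_{2w}*f,\qquad F_w:=u_wB_w^{p/2-1},$$
with $F_w=0$ where $B_w=0$. By \eqref{LP},
\begin{equation}\label{lip}
|f_w(t,y')|+w|\partial_yf_w(t,y')|\lesssim u_w(t,y)\qquad\text{for }|y-y'|\le C_0w/2 .
\end{equation}
For $|h|\le b$ one has $\frac12((b+h)^p+(b-h)^p)-b^p\gtrsim h^2b^{p-2}$. Take $b=\chi_{2w}*f$ and $h=h_w*f$, so that $b\pm h$ are translates of $\chi_w*f$. The integrals of the left side telescope in $w$. H\"older's inequality gives $F_w^2\le\chi_{C_0w}*(h^2b^{p-2})$. Therefore
\begin{equation}\label{energy}
\sum_w\|F_w\|_2^2\lesssim\|f\|_p^p .
\end{equation}

Call the curve $v+Q$ \emph{tame} on $I$ at width $w$ if $B_w$ has average at most $C_1\sigma$ over $I$ along every polynomial curve that stays within $100w$ of it. We choose $C_1$ and a power of two $C_2$ so large that the following holds:
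\begin{equation}\label{tame}
\parbox{0.85\textwidth}{if $x\in I$ and $\phi_{C_2w}*\A_I^Qf(x,y)\le\sigma$, then every curve within $C_0w$ of $y-Q(x)+Q$ on $I$ is tame.}
\end{equation}
A factor $\tame$ always refers to the curve, interval and width of the term it multiplies. On a tame curve, H\"older's inequality gives
\begin{equation}\label{holder}
\av{u_w^Q(\cdot,v)}_I\lesssim\sigma^{1-p/2}\av{F_w^Q(\cdot,v)}_{s,I},
\end{equation}
and the same holds on all curves within $100w$ of it.

Call weights $\xi_w(x,k)\ge0$ \emph{packed} if $\int_J\sum_{k:I_k(x)\subset J}\xi_w(x,k)\,dx\lesssim|J|$ for all $J$ and $w$. Combine \eqref{holder}, Minkowski's inequality, the Carleson embedding theorem and \eqref{energy}. For packed weights and any curves $Q=Q(w,x,k)$, we get
\begin{equation}\label{packed}
\sum_{w,k}\iint\xi_w(x,k)\,\tame|\A^Q_{I_k(x)}u_w|^2\lesssim\mathbf E .
\end{equation}
If also $\sum_w\xi_w(x,k)\lesssim1$, the Cauchy--Schwarz inequality gives
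\begin{equation}\label{error}
\Big\|\sup_k\sum_w\xi_w(x,k)\,\tame\A^Q_{I_k(x)}u_w\Big\|_2^2\lesssim\mathbf E .
\end{equation}

\subsection{A crossing lemma}

\begin{lemma}\label{cross}
Let $0<\alpha<\alpha'$, $r>0$ and $\Lambda\ge1$. Call a time $k$ \emph{high} for $x$ if $\mu_{I_k(x)}(Q_x,\Lambda r)\ge\alpha'$, and \emph{low} if $\mu_{I_k(x)}(Q_x,r)\le\alpha$. Let $n_J(x)$ be the largest $n$ for which there are times $k_1\le k_1'<k_2\le k_2'<\dots\le k_n'$ with $I_{k_1}(x)\subset J$, each $k_i$ high and each $k_i'$ low. Then
$$\int_Jn_J\lesssim\frac{\alpha'}{\alpha'-\alpha}\log(2\Lambda)\,|J| .$$
\end{lemma}

\begin{proof}
To a pair $(I,Q)$ associate the set $E:=\{t\in I:\|Q_t-Q\|_I\le\Lambda r\}$. Say that the pair is \emph{alive} on $I'\subset I$ if $E$ has density greater than $\alpha$ in every interval between $I'$ and $I$.

Go through the intervals $I\subset J$ by decreasing length. Select $(I,Q)$ whenever $\mu_I(Q,\Lambda r)\ge\alpha'$ and no selected pair alive on $I$ is within $2\Lambda r$ of $Q$. The points of $E$ along which the pair never dies have measure at least $(\alpha'-\alpha)|I|$. These sets are disjoint for different selected pairs. Hence the selected intervals have total length at most $|J|/(\alpha'-\alpha)$.

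Let $\ell:=\lceil\log_24\Lambda\rceil$, and split the indices $i$ of $x$ into groups of $2\ell+1$ consecutive ones. Each full group contains a high time $k$ and low times $k'\ge k+\ell$ and $k''\ge k'+\ell$. Charge it to a selected pair $(I,Q)$ that is alive on $I_k(x)$ and within $2\Lambda r$ of $Q_x$ there. By \eqref{metric}, on $I_{k'}(x)$ the curves $Q_t$, $t\in E$, are within $r$ of $Q_x$. So the pair is dead by time $k'$, and $x$ charges it only once.

Any $x'\in I_{k''}(x)$ charging the same pair does so at a time before $k'$. Thus both $Q_x$ and $Q_{x'}$ are within $r/2$ of $Q$ on $I_{k''}(x)$. The points charging the pair therefore have density at most $\alpha$ in $I_{k''}(x)$. Taking the maximal such intervals, we see that they have measure at most $\alpha|I|$. Now sum over the pairs.
\end{proof}

\subsection{Clusters, strands and blocks}

Fix $0<\delta\le1$ and $1.01\le\vt'<\vt\le1.1$. Constants may now depend on $\vt-\vt'$. Put $A:=10D$.

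\step{}{Clusters.} On an interval $I$, call a ball $(Q,r)$, $r\ge0$, \emph{heavy} if $\mu_I(Q,r)\ge\delta$. Call it \emph{isolated} if, in addition, $\mu_I(Q,Ar)<1.5\delta$. Two balls \emph{touch} if $\|Q-Q'\|_I\le r+r'$.

Two heavy balls inside the $A$-fold dilate of an isolated ball share some $Q_t$, and so they touch. In particular, if at most four heavy balls touch successively and the largest is isolated, then all of them touch. Thus touching is an equivalence relation on isolated balls. Its classes are the \emph{clusters} on $I$; we write $I_c=I$ for such a cluster $c$.

The \emph{center} $(Q_c,r_c)$ of $c$ is a heavy ball of least radius among those touching every ball of $c$. The \emph{core} of $c$ is $\{x\in I:\|Q_x-Q_c\|_I\le r_c\}$. Its \emph{members} are the $x\in I$ with $(Q_x,r)\in c$ for some $r$. Put
$$\m_c(w):=\max\{\mu_I(Q,w):\|Q-Q_c\|_I\le2w\}\quad(w\ge r_c),\qquad\m_c(w):=0\quad(w<r_c).$$
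This is a nondecreasing function of $w$. The remark on touching balls shows that:
\begin{itemize}
\item the cores on $I$ are disjoint, and each has density at least $\delta$;
\item the members of $c$ have density less than $1.5\delta$;
\item an isolated ball touching the center of $c$ belongs to $c$;
\item if $(Q',r')\in c$, the ball $(Q,r)$ is heavy, $r\le r'$ and $\|Q-Q'\|_I\le(A-1)r'$, then
\begin{equation}\label{center}
r_c\le r,\qquad\|Q-Q_c\|_I\le2r,\qquad\m_c(r)\ge\mu_I(Q,r).
\end{equation}
\end{itemize}

A cluster $c'$ on a half $I'$ of $I$ is a \emph{child} of $c$ if some ball $(Q,r)$ belongs to both. By \eqref{metric}, two balls isolated on both intervals touch on one if and only if they touch on the other. Hence \emph{a cluster has at most one parent, and at most one child on each half}. The cores of $c$ and $c'$ have measures at least $\delta|I|$ and $\delta|I|/2$, and both lie in $\{t:\|Q_t-Q\|_I\le Ar\}$. So they meet, and
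\begin{equation}\label{drift}
\|Q_c-Q_{c'}\|_{I'}\le r_c/2+r_{c'} .
\end{equation}

\step{}{Strands.} Fix a width $w$ and proceed in order of time. A cluster with $\m_c(w)\ge\vt\delta$ that is not yet in a $w$-strand becomes the \emph{top} of a new \emph{$w$-strand} $\Sigma$. The strand contains all descendants of the top that are reached through clusters with $\m(w)\ge\vt'\delta$, the last one included. Let $Q_\Sigma$ be the central curve of the top. By monotonicity,
\begin{equation}\label{nested}
\text{every $w$-strand is contained in a $2w$-strand.}
\end{equation}
Call a top $c$ \emph{regular} if $\mu_{I_c}(Q_c,(A+1)w)\le1.4\delta$.

If $c_j,\dots,c_k=c$ is the chain from the top of $\Sigma$ to $c$, put $\beta_w(c):=\frac2w\sum_{l=j}^k2^{l-k}r_{c_l}$. Put $\beta_w(c):=0$ if $c$ is in no $w$-strand. Every $r_{c_l}$ here is at most $w$, so \eqref{drift} gives
\begin{equation}\label{beta}
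\|Q_\Sigma-Q_c\|_{I_c}\le\beta_w(c)\,w,\qquad\sum_w\beta_w(c)\le8 .
\end{equation}

\step{}{Blocks.} Fix $x$. To each width $w$ attach two switches, initially off.
\begin{itemize}
\item The first turns on when $\mu_{I_k(x)}(Q_x,w)\ge1.2\delta$, and off when this density is below $1.1\delta$.
\item The second turns on when $\mu_{I_k(x)}(Q_x,Aw)\le1.3\delta$, and off when this density exceeds $1.4\delta$.
\end{itemize}
When the first is on for $w$, it is on for all larger widths. When the second is on, it is on for all smaller widths. Call $w$ \emph{active} when both are on; the ball $(Q_x,w)$ is then isolated.

At the first time $k_b$ at which some width is active, choose an active width $w_b$ that stays active longest. This run of times is a \emph{block} $b$. Repeat after $b$ has ended. By the greedy choice, a run of activity of any width meets at most two blocks.

For $k\in b$, let $c_k(x)$ be the cluster on $I_k(x)$ containing $(Q_x,w_b)$. These clusters form a chain of children. By \eqref{center},
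\begin{equation}\label{block}
\|Q_x-Q_{c_k(x)}\|_{I_k(x)}\le2w_b,\qquad\m_{c_k(x)}(w_b)\ge1.1\delta,\qquad\mu_{I_k(x)}(Q_x,Aw_b)\le1.4\delta .
\end{equation}

\begin{lemma}\label{count}
The following weights are packed:
\begin{enumerate}
\item[(a)] $\beta_w(c)$, where $c$ is either $c_k(x)$ or the cluster on $I_k(x)$ whose core contains $x$;
\item[(b)] the indicator that $x$ lies in the core of a regular top of a $w$-strand on $I_k(x)$;
\item[(c)] the indicator that $k$ starts a block of $x$ during which $w$ is at some time active.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) There are at most $1/\delta$ clusters on $J$. Summing the geometric series in the definition of $\beta_w$, we reduce to the weight $r_c/w$, for $x$ in the core of a cluster $c$ of a $w$-strand. There $\mu_{I_c}(Q_x,4w)\ge1.01\delta$. If $r_c>2^{-j}w$, then $\mu_{I_c}(Q_x,2^{-j}w)<\delta$ by \eqref{center}. By Lemma \ref{cross}, such times number $O(j+1)$ on average. Multiply by $2^{-j}$ and sum.

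(b) At such a time, $\mu(Q_x,4w)\ge\vt\delta$ and $\mu(Q_x,Aw)\le1.4\delta$. Between two such times, endpoints included, there is one at which $\mu(Q_x,w)<\vt'\delta$ or $\mu(Q_x,Aw)\ge1.5\delta$. Otherwise $(Q_x,w)$ would be isolated throughout, and its clusters would place the second top in the strand of the first. Now apply Lemma \ref{cross} twice.

(c) Between two runs of activity, one of the switches turns off and on again. Apply Lemma \ref{cross} to each switch.
\end{proof}

\subsection{The $TT^*$ argument}

For each strand $\Sigma$, let $Z^\Sigma(t,v)$ be a real function in $L^2$. Take a block $b$ of $x$, a time $K\in b$, and a width $w_0$ with $\m_{c_K(x)}(w_0)\ge\vt\delta$. Put
\begin{equation}\label{Y}
Y:=\sum_{w\ge w_0}\psi_w^**\Big[\av{Z^\Sigma}_{I_K(x)}-\one_{\{c_{k_b}(x)\in\Sigma\}}\av{Z^\Sigma}_{I_{k_b}(x)}\Big](y-Q_\Sigma(x)),
\end{equation}
where $\Sigma$ is the $w$-strand containing $c_K(x)$. Let $Y^\sharp(x,y):=\sup_{b,K,w_0}|Y|$. The following estimate is the core of the paper.

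\begin{proposition}\label{key}
For every $\lambda>0$,
$$|\{Y^\sharp>\lambda\}|\lesssim\delta\,\lambda^{-2}\sum_\Sigma\|Z^\Sigma\|_2^2 .$$
\end{proposition}

\begin{proof}
\step{Step 1.}{Linearization.} By symmetry, consider a bounded set $G$ on which $\sup Y>\lambda$. Let $C$ be a large constant. For each $x$, Vitali's lemma gives finitely many points $y_i$ and parameters $(b_i,K_i,w_i)$ at which $Y>\lambda$. The intervals $[y_i-Cw_i,y_i+Cw_i]$ are disjoint, and $\sum_iw_i$ is at least a fixed multiple of the measure of the section of $G$ at $x$. Taking the $y_i$ rational makes the choice measurable. By exhaustion, we may assume that it takes finitely many values.

Let $\nu:=dx\sum_iw_i\delta_{y_i}$, so that $|G|\lesssim\|\nu\|$. We denote its points by $z=(x,y)$, with parameters $b,K,w_z$, and use primes for a second point. By disjointness, for all $x'$, $y$ and $W\ge0$,
\begin{equation}\label{vitali}
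\sum_i\frac{w_i}{\max(W,w_i)}\,\one_{\{|y-y_i|\le C\max(W,w_i)\}}\lesssim1,
\end{equation}
where the sum is over the points above $x'$.

Write $\int Y\,d\nu=\sum_\Sigma\av{Z^\Sigma,g_\Sigma}$. It suffices to prove that
\begin{equation}\label{goal}
\sum_\Sigma\|g_\Sigma\|_2^2\lesssim\delta\|\nu\| .
\end{equation}

\step{Step 2.}{Telescoping.} Expand the left side of \eqref{goal} as an integral over pairs $z,z'$, say with $K\le K'$. Put $k_0:=\max(k_b,k_{b'})$. The factors in $t$ are orthogonal if $k_0>K$. Otherwise, with $\mathbf d$ as in \eqref{dl}, a $w$-strand $\Sigma$ used by both points contributes
$$\big(\mathbf d(K)-\one_{\{\Sigma\text{ starts by time }k_0\}}\mathbf d(k_0)\big)\,\Delta_w\big(y-y'-Q_\Sigma(x)+Q_\Sigma(x')\big).$$

Consider the term with $\mathbf d(l)$, where $l\in\{K,k_0\}$. If it is nonzero, then $l\in b\cap b'$ and $c_l(x)=c_l(x')=:c$. By \eqref{nested}, the contributing widths form a half-line $w\ge W_l$, with $W_l\ge\max(w_z,w_{z'})$. Put $\zeta:=y-y'-Q_c(x)+Q_c(x')$. By \eqref{LP} and \eqref{beta}, the sum over these widths is
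$$\phi_{W_l}(\zeta)+O\Big(\sum_{w\ge W_l}\beta_w(c)\,w^{-1}\one_{\{|\zeta|\le Cw\}}\Big).$$

The time $l$ is one of $K,k_b,k_{b'}$, so $l$ and $c$ are determined by one of the two points. The other point lies above a member of $c$. Integrate the error term over that other point. By \eqref{vitali} and \eqref{beta}, the errors contribute $O(\delta\|\nu\|)$ in total.

The term $-\mathbf d(k_0)\phi_{W_{k_0}}(\zeta)$ is nonpositive, and we discard it. It remains to show that, for each fixed $z$,
\begin{equation}\label{row}
2^K\int\phi_{W_K}(\zeta)\,d\nu(z')\lesssim\delta,
\end{equation}
where $z'$ ranges over the points with $K\in b'$, $K'\ge K$ and $c_K(x')=c_K(x)$.

\step{Step 3.}{Checkpoints.} Along a chain $c_K,c_{K+1},\dots$ of descendants of $c_K(x)$, let $\widehat W_l$ be the least width $w\ge w_z$ such that $\m_{c_j}(w)\ge\vt'\delta$ for all $K\le j\le l$. This quantity is nondecreasing in $l$ and depends only on the interval of $c_l$. Moreover $W_K=\max(w_{z'},\widehat W_{K'})$.

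Call $c_l$ a \emph{checkpoint} if $\m_{c_l}(\widehat W_l)\ge\vt\delta$ and $l$ is the first such time with this value of $\widehat W_l$. We keep only the checkpoints that some $x'$ reaches within its block $b'\ni K$.

Fix $x'$. By \eqref{vitali}, the points with $w_{z'}>\widehat W_{K'}$ contribute $O(1)$ to the integral in \eqref{row}. The other points contribute $O(1)$ for each value of $\widehat W_{K'}$ that occurs. Each such value has a checkpoint of which $x'$ is a member, because $\m_{c_{K'}}(w_{z'})\ge\vt\delta$. Hence the left side of \eqref{row} is
$$O\Big(2^K\delta\sum_{\text{checkpoints }c}|I_c|\Big).$$

It now suffices to show that the checkpoints following a checkpoint $c$ cover at most a fixed proportion of $I_c$. Let $W$ be the value of $\widehat W$ at $c$. Choose $Q$ with $\|Q-Q_c\|_{I_c}\le2W$ such that the set $E:=\{t\in I_c:\|Q_t-Q\|_{I_c}\le W\}$ has density at least $\vt\delta$.

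Suppose that $x'$ reaches a later checkpoint within $b'$. Then $\widehat W$ has increased, so $W<w_{b'}$ by \eqref{block}. Thus $\|Q-Q_{x'}\|\le4w_{b'}$ on all the intermediate intervals. By \eqref{block} again, the density of $E$ in each of them is at most $1.4\delta$. If it also stayed at least $\vt'\delta$, then \eqref{center} would prevent $\widehat W$ from increasing. So the density of $E$ falls below $\vt'\delta$ before it exceeds $1.4\delta$.

This density is a martingale, and it at most doubles in one step. If the event just described has probability $\pi$ in $I_c$, optional stopping gives
$$\vt\le\pi\vt'+2.8(1-\pi).$$
Hence $\pi\le1-(\vt-\vt')/2.8$. This proves \eqref{row}.
\end{proof}

\subsection{A single band of densities}

With $c=c_K(x)$, define
$$\mathcal N_{\delta,\vt}f:=\sup\phi_w*\A_{I_K(x)}^{Q_c}f,\qquad
\mathcal B_{\delta,\vt}f:=\sup\Big|\sum_{w_1\le w<w_2}\Delta_w*\A_{I_K(x)}^{Q_c}f\Big| .$$
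Both suprema run over the blocks $b$ of $x$ and the times $K\in b$. In the first we require that $\m_c(w)\ge\vt\delta$, and that the first switch of $w$ is on at some time of $b$. In the second we require that $\m_c(w_1)\ge\vt\delta$, and that each $w\in[w_1,w_2)$ is active at some time of $b$. The value $w_2=\infty$ is allowed.

\begin{proposition}\label{band}
For every $\lambda>0$,
$$|\{\mathcal B_{\delta,\vt}f>\lambda,\ \mathcal N_{\delta,\vt'}f\le\sigma\}|\lesssim\delta^{-\ep}\lambda^{-2}\,\mathbf E .$$
\end{proposition}

\begin{proof}
Suppose that $\mathcal N_{\delta,\vt'}f(x,y)\le\sigma$, and fix $b,K,w_1,w_2$ as above. For $w\ge w_1$, let $\Sigma$ be the $w$-strand containing $c_K(x)$. By \eqref{tame} and \eqref{beta}, the vertical translates of $Q_\Sigma$ passing within $C_0w/2$ of $(x,y)$ are tame on $I_l(x)$, whenever $k_b\le l\le K$ and $c_l(x)\in\Sigma$.

\step{Step 1.}{Straightening.} Replace $\Delta_w*\A^{Q_c}_{I_K(x)}f$ by $\psi_w^**\A^{Q_\Sigma}_{I_K(x)}f_w$. By \eqref{lip}, the error is $O(\beta_w(c)\A^{Q_c}_{I_K(x)}u_w)$. It is controlled by \eqref{error} and Lemma \ref{count}(a).

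\step{Step 2.}{The start of the block.} Subtract $\psi_w^**\A^{Q_\Sigma}_{I_{k_b}(x)}f_w$ for those $w\in[w_1,w_2)$ with $c_{k_b}(x)\in\Sigma$. By \eqref{nested}, these widths form an interval, and the subtracted terms depend only on $b$ and $w$. We use the standard inequality
$$\Big\|\sup_W\Big|\sum_{w\ge W}\psi_w^**g_w\Big|\Big\|_{L^2(\R)}^2\lesssim\sum_w\|g_w\|_{L^2(\R)}^2,$$
which follows by comparison with $\phi_W*\sum_w\psi_w^**g_w$. Apply it for each $x$ and $b$ with $g_w=\tame\A^{Q_\Sigma}_{I_{k_b}(x)}f_w$. The total is $O(\mathbf E)$, by \eqref{packed} and Lemma \ref{count}(c).

\step{Step 3.}{The main term.} What remains is a difference of two expressions \eqref{Y}, with
$$Z^\Sigma(t,v):=\tame\av{f_w^{Q_\Sigma}(\cdot,v)}_{I_\Sigma}\one_{I_\Sigma}(t)+\sum_{c\in\Sigma}\tame\av{f_w^{Q_\Sigma}(\cdot,v)\h_{I_c}}_{I_c}\h_{I_c}(t).$$
Here $I_\Sigma$ is the interval of the top, and we keep the first term only for regular tops. This is legitimate, since that term matters only when $\Sigma$ starts after time $k_b$. In that case \eqref{block} forces $w<w_b$ and shows that the top is regular.

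By Proposition \ref{key}, it suffices to prove that
$$\delta\sum_\Sigma\|Z^\Sigma\|_2^2\lesssim\delta^{-\ep}\,\mathbf E .$$
We bound each $\delta|I_c|$ by the measure of the core of $c$. The tops then contribute $O(\mathbf E)$, by \eqref{packed} and Lemma \ref{count}(b).

If $x$ is in the core of $c\in\Sigma$, then $\mu_{I_c}(Q_x,2w)\ge\delta$. Apply Lemma \ref{select} with $\J_0=\{[0,1)\}$, $r=2w$ and $\delta/4<2^{-n}\le\delta/2$. In each corona, assign $x$ to a pair $a$ furnished at the first time $\tau$ with $\mu_{I_\tau(x)}(Q_x,2w)\ge\delta$. For $I_c=I_k(x)$, estimate \eqref{lip} gives
$$|\D_{I_c}^{Q_\Sigma}f_w|\le|\D_{I_c}^{Q_a}f_w|+C\big(\beta_w(c)+2^{\tau-k}\big)\A_{I_c}^{Q_\Sigma}u_w .$$
The last weight is bounded and packed, so this term contributes $O(\mathbf E)$.

For the first term, fix $s<s'<2$. By \eqref{holder} and \eqref{omega}, on the relevant intervals $I\in\C(J)$ we have
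$$\av{|f_w^{Q_a}|}_I\lesssim\sigma^{1-p/2}\av{(F_w/\omega_J)^{Q_a}}_{s',I}.$$
Lemma \ref{forest} bounds the contribution of $\C(J)$ by a multiple of $\delta^{-\ep}\sigma^{2-p}\|\one_JF_w/\omega_J\|_2^2$. Sum over $J$ and $w$, using \eqref{omega} and \eqref{energy}.
\end{proof}

\subsection{Summing the bands}

Put $\delta_i:=1.05^{-i}$ for $i\ge0$, and
$$\mathfrak M_{\delta,\vt}f:=\M_\delta f+\sup_{\delta_i\ge\delta}\mathcal N_{\delta_i,\vt}f .$$
Telescoping up to the width $w_b$ and using \eqref{block}, we get $\mathcal N_{\delta_i,\vt}f\le\mathcal B_{\delta_i,\vt}f+C\M_{\delta_i}f$.

Next, expand an average occurring in $\M_\delta f$ as $\sum_{w\ge w_0}\Delta_w*\A_I^{Q_x}f$. Group the widths according to
$$1.2\delta_i\le\mu_I(Q_x,w)<1.26\delta_i .$$
There are $O(\log(2/\delta))$ groups, all with $\delta_i\ge\delta/2$. We treat one group, at points where $\M_\delta f\le\sigma$.
\begin{itemize}
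\item There are $O(1)$ widths with $\mu_I(Q_x,Aw)>1.3\delta_i$. The indicator of this event is packed, by Lemma \ref{cross}, so \eqref{error} applies.
\item The other widths form an interval and are active for the density $\delta_i$. Let $r$ be the least radius with $\mu_I(Q_x,r)\ge\delta_i$. By \eqref{center} and \eqref{lip}, replacing $Q_x$ by $Q_c$ costs $O((r/w)\A_I^{Q_x}u_w)$. The weight $r/w$ is packed, exactly as in Lemma \ref{count}(a), so \eqref{error} applies again. After the replacement, the sum is at most $\mathcal B_{\delta_i,\vt}f$.
\end{itemize}
Proposition \ref{band} therefore gives
\begin{equation}\label{recursion}
|\{\mathfrak M_{\delta,\vt}f>\lambda\}|\le|\{\mathfrak M_{\delta/2,\vt'}f>\sigma\}|+C\delta^{-\ep}\lambda^{-2}\sigma^{2-p}\|f\|_p^p .
\end{equation}

Let $f=\one_H$, so that every $\mathfrak Mf$ is at most $2$. Let $\lambda<2$ and fix an integer $R$. Apply \eqref{recursion} $R$ times, with the heights $2(\lambda/2)^{j/R}$ and the thresholds $\vt=1.01+0.09j/R$, for $0\le j\le R$. We obtain
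$$|\{\M_\delta\one_H>\lambda\}|\lesssim_R\delta^{-\ep}\lambda^{-p-1/R}|H| .$$
Since $p>1$ and $R$ are arbitrary, interpolation with $L^\infty$ proves Theorem \ref{dyadic}(ii). \qed

\section{The $L^p$ bound}\label{SLp}

In this section every operator carries a width. For a class of such operators, let $\RR_p$ be the best constant in
$$\Big\|\Big(\sum_i\one_{X_i}(x)|S_if_i|^2\Big)^{1/2}\Big\|_p\le\RR_p\Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\|_p .$$
Here $(S_i)$ is any finite family from the class, and sets $X_i\subset[0,1)$ belonging to operators of equal width are disjoint. These constants interpolate in $p$, and $\RR_2$ is at most the largest $L^2$ norm in the class.

\subsection{Forest operators}

A \emph{forest operator} of width $w$ and size $L$ has the form $Sf=\varphi_w*S^0f$, where $|\varphi_w|\le C\chi_{Cw}$ for a fixed $C$. The function $S^0f$ vanishes unless $x\in\bigcup_aE_a$, for some forest of size $L$. For $x\in E_a$, it is given by one of the two formulas
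$$\sum_{\substack{k_1(x)\le k<k_2(x)\\ I_k(x)\in\I_a}}e_k(x)\,\D_{I_k(x)}^{Q_a}f\qquad\text{or}\qquad\A^{Q_a}_{I_{k_1(x)}(x)}f .$$
The families $\I_a$ are arbitrary. We require that $I:=I_{k_1(x)}(x)$ lies in $I_a$ and that $\|Q_x-Q_a\|_I\le w$.

\begin{proposition}\label{Rforest}
Forest operators of size $L$ satisfy $\RR_p\lesssim L^\ep$ for all $1<p<\infty$.
\end{proposition}

\begin{proof}
The case $p=2$ follows from Lemma \ref{forest}. Since
$$\A_{I_{k_1}}=\A_{I_N}-\sum_{k_1\le k<N}\h_{I_k}(x)\D_{I_k},$$
we may assume that $k_1=N$ in the second formula. In that case $\I_a$ denotes the family of intervals that occur.

\step{Case 1.}{$p<2$.} Suppose first that $\mu_I(Q_a,w)\ge2^{-n}$ for all $I\in\I_a$. Then $\mu_I(Q_x,2w)\ge2^{-n}$ on every interval used by $x$. Put $B:=(\sum_i|f_i|^2)^{1/2}$, $F_i:=|f_i|B^{p/2-1}$ and $s:=2/p$.

At a point where $\M_{2^{-n}}B\le\lambda$, H\"older's inequality shows that every interval and curve used satisfies
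$$\av{|(\varphi_w*f_i)^{Q_a}|}_I\lesssim\lambda^{1-p/2}\av{\widetilde F_i^{\,Q_a}}_{s,I},\qquad\widetilde F_i:=(\chi_{Cw}*F_i^s)^{1/s}.$$
Also $\sum_i\|\widetilde F_i\|_2^2\le\|B\|_p^p$. Lemma \ref{forest} gives
$$\iint_{\{\M_{2^{-n}}B\le\lambda\}}\sum_i|S_if_i|^2\lesssim L^\ep\lambda^{2-p}\|B\|_p^p .$$
Together with Theorem \ref{dyadic}(ii), this is a weak type $(p,p)$ estimate. By interpolation, $\RR_p\lesssim(2^nL)^\ep$.

In general, this bound handles the intervals with $\mu_I(Q_a,w)\ge L^{-6}$. Split the others according to $\mu_I(Q_a,w)\approx2^{-n}$. For one such piece, shrink each time range until its endpoints belong to the piece. Lemma \ref{thin} then gives $\RR_2\lesssim L^{1/2}2^{-n/6}\lesssim2^{-n/12}$; for the second formula this is immediate. Interpolate with the bound $2^{\ep n}$ at a smaller exponent, and sum over $n$.

\step{Case 2.}{$p>2$.} By interpolation, it suffices to show that
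\begin{equation}\label{restricted}
\iint_G\sum_i|S_if_i|^2\lesssim(L|H|/|G|)^\ep\,|G|\qquad\text{whenever }\sum_i|f_i|^2\le\one_H .
\end{equation}
After enlarging the widths by a fixed factor, we have $|S_if|^2\lesssim\chi_{w_i}*|S_i^0f|^2$. Call $\{x\}\times[y-w,y+w]$ the \emph{$w$-segment} of $(x,y)$. If $\chi_w*\one_G(x,y)>2^{-j}$, this segment lies in $\{M_y\one_G>2^{-j}\}$, a set of measure $O(2^j|G|)$. Summing over $j$, we may therefore replace the left side of \eqref{restricted} by
$$\sum_i\iint_{G[w_i]}|S_i^0f_i|^2,$$
where $G[w]$ is the set of points whose $w$-segment lies in $G$. By the case $p=2$, we may assume that $|G|\le|H|$. Put $\varrho:=(|G|/(L|H|))^3$.

We mark parts of $G$ in stages $k=0,\dots,N$. For $R=(I,Q,w,v)$ with $|I|=2^{-k}$ and $w\in\{w_i\}$, let $X_R$ be the set of $x\in I$ such that
\begin{itemize}
\item $\|Q_x-Q\|_I\le w$, and
\item the unmarked part of $G$ fills at least half of the $w$-segment of $(x,v+Q(x))$.
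\end{itemize}
As long as some $R$ has $|X_R|\ge\varrho|I|$, select it, and mark the unmarked part $G_R$ of $G$ in these segments. The process terminates, and $\sum_Rw_R|X_R|\le|G|$.

For a selected $R$, let $R^w:=\{(t,y):t\in I_R,\ |y-v_R-Q_R(t)|\le2(w+w_R)\}$. Put
$$\Omega:=\sum_R\one_{R^{w_R}}\,(M\one_{X_R})^{1-\ep}.$$
By Kolmogorov's inequality, $\|\Omega\|_1\lesssim\varrho^{-\ep}|G|$.

Fix an operator $S^0$ of width $w$. For $(x,y)\in G[w]$, let $k^*\le\infty$ be the first stage after which more than half of its $w$-segment is marked. We split $S^0f(x,y)$ at time $k^*$.

For the terms with $k<k^*$, the selection rule says that Lemma \ref{thin} applies on each curve $v+Q_a$. Their squared $L^2$ norm is $O(L\varrho^{1/3}\|f\|_2^2)$. The same bound is immediate for the second formula.

For the terms with $k\ge k^*$, use
$$1\le2\sum_{R\text{ of stage}\le k^*}\chi_w*\one_{G_R}(x,y).$$
The summand is at most $\one_{X_R}(x)\min(1,w_R/w)$. Where it is nonzero, the terms in question involve only the values of $f$ on $R^w$, because $\|Q_a-Q_R\|_{I_k(x)}\le w+w_R$. Apply Lemma \ref{forest} to $f\one_{R^w}$ and the sets $E_a\cap X_R$. These terms contribute at most a multiple of
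$$L^\ep\sum_R\min(1,w_R/w)\iint_{R^w}|f|^2(M\one_{X_R})^{1-\ep}\lesssim L^\ep\iint|f|^2\,M_y\Omega .$$

Use these two bounds for $f_i\one_{\{M_y\Omega\le1\}}$, and the case $p=2$ for the rest of $f_i$. The total is at most a multiple of
$$L\varrho^{1/3}|H|+L^\ep\iint_H\min(1,M_y\Omega)\lesssim|G|+L^\ep|H|^\ep(\varrho^{-\ep}|G|)^{1-\ep}.$$
This proves \eqref{restricted}.
\end{proof}

\begin{lemma}\label{sum}
Suppose that a class satisfies $\RR_p\lesssim B$ for all $1<p<\infty$. Consider sums $\sum_{J\in\J}S_J$ of operators $S_J=\one_JS_J\one_J$ from this class, of a common width, such that $\|\omega_J^qS_J\omega_J^q\|_{2\to2}\lesssim_qB$ for all $q$. Then these sums also satisfy $\RR_p\lesssim B$ for all $1<p<\infty$.
\end{lemma}

\begin{proof}
For fixed $i,j\ge1$, the summands of $\sum_J\one_{\{\omega_J=i\}}S_J\one_{\{\omega_J=j\}}$ have disjoint inputs and disjoint outputs. So these operators satisfy $\RR_p\lesssim B$ and $\RR_2\lesssim_qB(ij)^{-q}$. Interpolate, and sum over $i$ and $j$.
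\end{proof}

\subsection{Averages near a forest}

\begin{proposition}\label{side}
Take a forest of size $4^{m+1}$. For $x\in E_a$, let $x\in I(x)\subset I_a$ and $\|Q_x-Q_a\|_{I(x)}\le2^mw$. Then, for fixed $C$, the operators
$$Uf:=\one_{\bigcup_aE_a}\,\phi_{Cw}*\A_{I(x)}^{Q_x}f$$
satisfy $\RR_p\lesssim2^{\ep m}$ for all $1<p<\infty$.
\end{proposition}

\begin{proof}
\step{Step 1.}{Popular points.} Restrict $U$ to the $x$ with $\mu_{I(x)}(Q_x,w)\ge2^{-n}$, and apply Lemma \ref{select} with $r=w$. The restricted operator is dominated by a sum $\sum_JU_J$ of positive forest operators, of width $2w$ and size $4^{n+1}$. By \eqref{omega},
$$\|U_J(\omega_J^qf)(x,\cdot)\|_2\lesssim\sup_{x\in I\in\C(J)}\av{\|f\|_{L^2_y}}_{3/2,I}.$$
The right side is constant on each stopping interval below $J$, and $\omega_J^{2q}$ has bounded average there. So Proposition \ref{Rforest} and Lemma \ref{sum} give $\RR_p\lesssim2^{\ep n}$.

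\step{Step 2.}{An approximation.} Let $I'(x)\ni x$ have length $2^{-m}|I(x)|$. Let $\nu_x$ be the distribution of $(Q_x-Q_a)(x)-(Q_x-Q_a)(t)$, for $t$ uniform in $I(x)$. It is supported in $[-2^mw,2^mw]$. On $E_a$, put
$$U'f:=(\chi_{Cw}*\nu_x)*\chi_{Cw}^{*5}*\A_{I'(x)}^{Q_a}f .$$
The last two factors form a forest operator, with $N$ increased to $N+m$.

For fixed $x$, the kernels $\chi_{Cw}*\nu_x$, one for each width, define a diagonal operator on $L^2(\R;\ell^2)$ of norm at most $1$. Its H\"ormander constant is $O(m)$. Indeed, for a translation $z$, the widths $w\ll2^{-m}|z|$ contribute nothing, a width $w\ge|z|$ contributes $O(|z|/w)$, and each of the other $O(m)$ widths contributes at most $2$. This is the mechanism of the shifted square function estimate in \cite{L}. By vector-valued Calder\'on--Zygmund theory, the operators $U'$ satisfy $\RR_p\lesssim2^{\ep m}$.

\step{Step 3.}{Unpopular points.} Expand $f^{Q_a}$ in Haar functions on $I(x)$. On an interval $I''\subset I(x)$, the oscillation of $Q_x-Q_a$ is at most $2^mw|I''|/|I(x)|$. The cancellation of $\h_{I''}$ therefore gives
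$$\|(U-U')f(x,\cdot)\|_2\lesssim4^m\,b_a(I(x)),\qquad b_a(I):=\sum_{I''\subset I}\frac{|I''|^2}{|I|^2}\big\|\av{f^{Q_a}\h_{I''}}_{I''}\big\|_{L^2_v}.$$
By the inequalities of Cauchy--Schwarz and Bessel, $\sum_{I\subset I_a}|I|\,b_a(I)^2\lesssim\|f\one_{I_a}\|_2^2$.

A ball of radius $2^mw$ for $\|\cdot\|_I$ is covered by $O(2^{dm})$ balls of radius $w/2$. Hence the $x\in E_a$ with $I(x)=I$ and $\mu_I(Q_x,w)\approx2^{-n}$ have density $O(2^{dm-n})$ in $I$. Restricted to the points with $\mu_{I(x)}(Q_x,w)\approx2^{-n}$, the operators $U-U'$ thus satisfy $\RR_2\lesssim2^{(d+3)m-n/2}$. By Steps 1 and 2, they also satisfy $\RR_p\lesssim2^{\ep(m+n)}$.

Interpolate, and sum over $n>4(d+3)m$. The remaining points are covered by Step 1.
\end{proof}

\subsection{Proof of Theorem \ref{Lp}}

Let $\varphi_w:=\kappa_w^**\kappa_w$. In $\varphi_w*T_{w,m,J}$, replace $Q_x$ by $Q_a$ at the times $k\ge\tau+m$. These terms then form a forest operator $S$. By \eqref{attach} and the Lipschitz regularity of $\varphi_w$,
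$$|\varphi_w*T_{w,m,J}f|\le|Sf|+C\sum_{i\ge0}\min(1,2^{m-i})\,U_i|f| .$$
Here $U_i$ is as in Proposition \ref{side}, with $I(x)=I_{\tau+i}(x)$, restricted to the $x$ with $\tau+i<\tau'$. So the operators $\varphi_w*T_{w,m,J}$ satisfy $\RR_p\lesssim2^{\ep m}$.

Proposition \ref{decay} verifies the hypothesis of Lemma \ref{sum}, since $\widehat\varphi_w(\eta)$ absorbs the factor $\log(2+|w\eta|)$. Hence the same bound holds after summing over $J$. Finally,
$$T_mf=\sum_wh_w^**\Big(\sum_J\varphi_w*T_{w,m,J}\Big)(h_w*f).$$
The Littlewood--Paley inequality for $(h_w)$ and its dual complete the proof of Theorem \ref{Lp}, and with it that of the Main Theorem. \qed

\section{Proofs of the corollaries}\label{SC}

\noindent\textbf{Proof of Corollary \ref{lines}.} Take $\gamma(x,t)=-u(x)t$ in Part (I). \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{radii}.} As in Section \ref{Prep}, it suffices to bound $\max_i|A_if|$, where $A_if:=\A^{Q_x}_{I_{k_i}(x)}f$ and $k_1\le\dots\le k_n$. The operator $A_1$ is bounded, by Minkowski's inequality.

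For each $j$, consider the differences $A_{(l+1)2^j+1}f-A_{l2^j+1}f$. Any combination of them with signs is an operator $T$ with $\iota=0$. By Theorem \ref{dyadic}(i) and Khintchine's inequality, their square function is bounded on $L^p$. As in the Rademacher--Menshov argument, each $A_if-A_1f$ is a sum of at most one such difference for each $j\le\log_2n$. \qed

\section{Final Remarks}\label{SF}

\subsection{The role of polynomials}

The proof of Part (II) uses only \eqref{metric} and finite dimensionality. Oscillatory integrals enter once, through van der Corput's estimate in Section \ref{SL2}. That estimate is applied to the difference of two curves, which is why no individual curve needs curvature.

\subsection{Some open questions}

\begin{enumerate}
\item Is $M_\Gamma$ bounded on $L^p$, $1<p<\infty$, for all $\gamma$ as in \eqref{gamma}? For $H_\Gamma$, Littlewood--Paley theory lets us treat the unpopular tubes with a separate forest for each width. For $M_\Gamma$, the choice of scale depends on $y$ and couples the widths. Proposition \ref{key} controls this coupling only for popular tubes.
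\item Can $\delta^{-\ep}$ in Part (II) be replaced by a power of $\log(2/\delta)$? A bound independent of $\delta$ would answer the first question.
\item Does Part (I) hold when the linear term is combined with non-integer powers of $t$? For $p=2$ and positive exponents other than $2$, see \cite{GL}.
\end{enumerate}

\end{document}
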